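\documentclass[reqno,a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ri}{\mathfrak{o}}
\newcommand{\mi}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
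\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\supp}{supp}

\title[Representations of unramified unitary groups]
{Representations of unramified unitary groups in every residual
characteristic: reduction to level zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an unramified unitary group, in any number of variables, over a
local field of residual characteristic $p$, where $p=2$ is allowed. We show
that the category of smooth representations of $G$ over $\ov{\Z}[1/p]$ is a
product of level zero categories of products of general linear and unramified
unitary groups. The equivalences come from support-preserving
$*$-isomorphisms of Hecke algebras, and wildly ramified strata are included.
Over $2$-adic fields the corresponding statement for ramified $U(n,n)$ is
false.
\end{abstract}

\maketitle

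\section*{Introduction}

Let $F/F_0$ be an unramified quadratic extension of non-archimedean local
fields of residual characteristic $p$, and let $G$ be the unitary group of an
$F/F_0$-hermitian space of dimension $N$. Our aim is to reduce the whole
smooth representation theory of $G$ to level zero, with no condition on $N$
or $p$. The case of main interest is $p=2$.

Howe and Moy \cite{HM} proposed to classify the representations containing a
given character of an open compact subgroup by identifying its Hecke algebra
with a Hecke algebra of a smaller group. Moy \cite{Moy1,Moy2} did this for
$U(2,1)$ and $GSp(4)$. Miyauchi \cite{Mi} classified the irreducible
representations of non-integral level of unramified $U(2,2)$ for odd $p$. For
the strata with non-compact centralizer $G'$, he obtained support-preserving
$*$-isomorphisms with Hecke algebras of $G'$ by comparing generators and
relations. As he points out, that method needs $G'$ to be tamely ramified.
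This condition fails in higher rank, and already for $U(2,2)$ when $p=2$.

Much more is now known for classical groups with $p$ odd. Stevens
\cite{St05,St08} constructed all supercuspidal representations, and Miyauchi
and Stevens \cite{MS} constructed types for all Bernstein blocks. Helm,
Kurinczuk, Skodlerack and Stevens \cite{HKSS} decomposed the category of
smooth representations by endo-parameters and conjectured that each factor is
equivalent to a level zero category; see also \cite{HKSS2,SY}. For inner
forms of $GL(N)$ such equivalences are due to Chinello \cite{Ch}. For tame
data and odd $p$ they are due to Adler, Fintzen, Mishra and Ohara \cite{AFMO}
for Bernstein blocks, and to Dat and Fintzen \cite{DF} over $\ov{\Z}[1/p]$.
Tame data account for all representations of $G$ when $p>N$. For $p=2$,
Fintzen and Schwein \cite{FS} construct tame supercuspidal representations.
None of these works gives a reduction to level zero for dyadic unitary groups.

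We consider pairs $(\beta,\wt\theta)$ made of an element $\beta$ of
$\mathrm{Lie}(G)$ and a family of semisimple characters attached to it. The
centralizer $G_\beta$ is a product of general linear and unramified unitary
groups over finite extensions of $F_0$, which may be wildly ramified. A point
$x$ of its building gives the pro-unipotent radical $U_x$ of a parahoric
subgroup of $G_\beta$, and a Heisenberg representation $\eta_x$ of an open
compact subgroup $J_x$ of $G$. Our main results, Theorems~\ref{thm:hecke}
and~\ref{thm:main}, give support-preserving $*$-isomorphisms and an
equivalence of categories
\[
\He(G_\beta//U_x,1)\simeq\He(G//J_x,\eta_x),\qquad
\Rep(G)\simeq\prod_{[\beta,\wt\theta]}\Rep^0(G_\beta).
\]
Here the product is over intertwining classes of pairs and $\Rep^0$ is the
level zero category. Both hold over $\ov{\Z}[1/p]$, so they apply to complex
and to $\ell$-modular representations, $\ell\neq p$. Over $\C$ the equivalence
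preserves temperedness, and on each factor it multiplies Plancherel measures
and formal degrees by an explicit constant.

The theory for odd $p$ descends from $GL_N(F)$ by the Glauberman
correspondence, which is not available for $p=2$. We replace $1/2$ by an
integer $\lambda$ of $F$ of trace one, and we restrict to $G$ semisimple
characters built from an additive character which need not be Galois
invariant. An elementary case of Shintani's norm map relates these
restrictions to invariant characters.

In Section~\ref{sec:prelim}, we state the results on $GL_N(F)$ that we use and
prove the descent lemma. In Section~\ref{sec:char}, we define the characters
for $G$, compute their intertwining and show that it implies conjugacy. In
Section~\ref{sec:exist}, we show that every non-zero representation contains
one of them. The outline of this argument is that of Stevens \cite{St05} and
Dat \cite{Dat}.

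In Section~\ref{sec:hecke}, we construct the Hecke algebra isomorphisms
without using a presentation. Moving Heisenberg representations along the
building of $G_\beta$ is an idea found in \cite{St08} and \cite{DF}. Here it
produces a central extension of $G_\beta$, and the main point is that this
extension splits. No Weil representation is used.

In Section~\ref{sec:class}, we deduce the classification. One would like to
drop the remaining hypothesis that $F/F_0$ is unramified, but
Proposition~\ref{prop:ramified} shows that the result then becomes false for
$p=2$. Note that our isomorphisms pass to level zero at once, while those of
\cite{Mi} remove a single stratum; we do not claim one-step isomorphisms for
wild strata.

\section{Preliminaries}\label{sec:prelim}

In this section, we recall the theory of semisimple characters of $GL_N(F)$
from \cite{BK}, \cite[\S3]{St05}, \cite{SS} and \cite{Sk}. The papers
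\cite{St05,SS} assume $p\neq2$ because of their applications to classical
groups. The general linear theory does not need this: it is developed for all
$p$ in \cite{Sk}, and used for all $p$ in \cite{Dat,HKSS}.

\subsection{Filtrations}

We write $\ri_0,\mi_0$ and $\ri_F,\mi_F$ for the valuation rings and maximal
ideals of $F_0$ and $F$. Let $\varpi\in F_0$ be a uniformizer and $\nu$ the
valuation, on any finite extension, with $\nu(\varpi)=1$. Since $F/F_0$ is
unramified, we can fix
\[
\lambda\in\ri_F^\times\quad\text{with}\quad\lambda+\ov\lambda=1.
\]
Fix a character $\psi_0$ of $F_0$ of conductor $\mi_0$ and put
$\psi(z)=\psi_0(\tr_{F/F_0}\lambda z)$. Then $\psi$ extends $\psi_0$ and has
conductor $\mi_F$.

Let $R=\ov{\Z}[1/p]\subset\C$, and let $\mu\subset R^\times$ be the group of
roots of unity of $p$-power order. As $R$ is a B\'ezout domain, finitely
generated projective $R$-modules are free. Representations are smooth and,
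unless stated otherwise, on $R$-modules. A representation \emph{contains} a
character of a pro-$p$ subgroup if the isotypic part is non-zero.

Let $(V,f)$ be a nondegenerate hermitian space of dimension $N$. Put
$A=\End_F(V)$ and $\wt G=A^\times$. Write $a\mapsto\ov a$ for the adjoint
anti-involution and put $\tau(g)=\ov g^{-1}$. Then $G=\wt G^\tau$ and
$\g=\{X\in A\mid\ov X=-X\}$. A subset of $A$ is \emph{stable} if
$a\mapsto\ov a$ preserves it. For a stable $\ri_F$-module $\mathcal L$, put
$\mathcal L^-=\mathcal L\cap\g$. By unramified descent
$\mathcal L=\mathcal L^-\otimes_{\ri_0}\ri_F$, and
\[
\pr(a)=\ov\lambda a-\lambda\ov a
\]
is a projection of $\mathcal L$ onto $\mathcal L^-$.

A \emph{lattice function} is a decreasing, left continuous map
$t\mapsto x(t)$ from the real line to the $\ri_F$-lattices in $V$, with
$x(t+1)=\varpi x(t)$. It is \emph{rational} if its jumps are rational; it is
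then a rescaled lattice sequence. Put
\[
\fa_{x,t}=\{a\in A\mid ax(u)\subset x(u+t)\text{ for all }u\},\qquad
\fa_{x,\infty}=0.
\]
An index $t+$ denotes the union over all indices larger than $t$, and
$\gr=\gr_x$ denotes the associated graded object. The dual of $x$ is
$(\tau x)(t)=\{v\mid f(v,x((-t)+))\subset\mi_F\}$. We have
$\ov{\fa_{x,t}}=\fa_{\tau x,t}$ and $\tau(gx)=\tau(g)\tau x$. If $\tau x=x$,
we call $x$ self-dual and put $\g_{x,t}=\fa_{x,t}^-$. For $c\in A$, put
$\psi_c(1+a)=\psi(\tr ca)$, where $\tr=\tr_{A/F}$.

\subsection{Semisimple strata}

Suppose that $E=F[\beta]\subset A$ is a product of fields $E_i$, and let
$V=\bigoplus V^i$ be the corresponding decomposition. Let $B$ be the
centralizer of $\beta$ in $A$ and put $\fb_{x,t}=\fa_{x,t}\cap B$. Let
$\wt\B(\beta)$ be the set of lattice functions $x=\bigoplus x^i$ such that
$zx^i(t)=x^i(t+\nu(z))$ for $z\in E_i^\times$. This is the enlarged building
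of $B^\times$. An \emph{$E$-line} is a one-dimensional $E_i$-subspace of some
$V^i$.

A \emph{stratum} $[x,t,\beta]$ consists of a rational lattice function, a
rational number $t\geq0$ and an element of $A$. Its equivalence class is given
by the coset $\beta+\fa_{x,-t}$. It is \emph{simple} if $\beta=0$, or if
$F[\beta]$ is a field, $x\in\wt\B(\beta)$, $\beta\notin\fa_{x,-t}$ and
\begin{equation}\label{eq:simple}
\{a\in\fa_{x,0}\mid[\beta,a]\in\fa_{x,-t}\}\subset\fb_{x,0}+\fa_{x,0+}.
\end{equation}
It is \emph{semisimple} if it is a direct sum of simple strata
$[x^i,t,\beta_i]$, no two of which have a sum equivalent to a simple stratum.
We call $\beta$ \emph{full} if some $[x,0,\beta]$ is semisimple. There is
then a positive $r(\beta)\in\frac1{N!}\Z\cup\{\infty\}$, depending only on the
minimal polynomial of $\beta$, such that for all rational $x\in\wt\B(\beta)$
the stratum $[x,t,\beta]$ is semisimple exactly when $t<r(\beta)$. We have
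$r(0)=\infty$.

\begin{prop}\label{prop:strata}
Let $\beta$ be full, $r=r(\beta)$, and let $x\in\wt\B(\beta)$ be rational.

(i) There is a $(B,B)$-bimodule map $s:A\to B$, independent of $x$, with
$s(\fa_{x,t})=\fb_{x,t}$ for all $t$. It is unique up to $\ri_E^\times$. Its
kernel is $[\beta,A]$, and $\ker s\cap\fa_{x,t}\subset[\beta,\fa_{x,t+r}]$.

(ii) Suppose that $\beta\neq0$ and that a decomposition $V=\bigoplus V_m$ into
$E$-lines splits $x$. There is a semisimple stratum $[x,r,\gamma]$ equivalent
to $[x,r,\beta]$ such that $\gamma$ preserves every $V_m$.

(iii) Let $0<t<r$ be rational, let $c\in\fa_{x,-t}$, and let $b$ be the class
of $s(c)$ in $\fb_{x,-t}/\fb_{x,(-t)+}$. Suppose that $\gr V$ is a semisimple
graded $(\gr E)[b]$-module. Then $\beta+c+\fa_{x,(-t)+}$ contains a full
element $\beta'$ with $x\in\wt\B(\beta')$ and $r(\beta')\geq t$. If moreover
$\beta\neq0$, $E$ is a field and $b\in\gr E$, one can arrange that
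$F[\beta']$ is a field and $r(\beta')=r$.
\end{prop}

For (i), see \cite[(1.3.4), (1.4.10)]{BK} and \cite[\S3]{St05}. For (ii),
apply \cite[Proposition 3.4]{St05} to the sum of one line from each $V^i$, and
copy the result onto the other lines. Part (iii) is the theorem on derived
strata, \cite[(2.2.8)]{BK}, \cite[\S6]{SS}, \cite[\S4]{Sk}. The hypothesis
there is that $b$ comes from a semisimple stratum in each
$\End_{E_i}(V^i)$, and ours implies it. Indeed, $\gr V^i$ is a sum of shifts
of modules $(\gr E_i)[T]/(\phi)$ with $\phi$ homogeneous and irreducible. Lift
each $\phi$ once to $E_i[T]$, lifting $T$ to $T$, and use companion matrices
in a lifted basis. Their eigenvalues are zero or minimal over $E_i$.

\subsection{Semisimple characters}

Iterating Proposition~\ref{prop:strata}(ii) gives full elements
$\beta=\gamma_0,\gamma_1,\dots,\gamma_l=0$ preserving every $V_m$. Put
$r_j=r(\gamma_{j-1})$, and let $\fb^j_{x,t}$ be the centralizer of $\gamma_j$
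in $\fa_{x,t}$. The lattices
\begin{equation}\label{eq:HJ}
\fH_x=\fb_{x,0+}+\sum_{j=1}^l\fb^j_{x,(r_j/2)+},\qquad
\fJ_x=\fb_{x,0+}+\sum_{j=1}^l\fb^j_{x,r_j/2}
\end{equation}
depend only on $(x,\beta)$, and $\fJ_x^2\subset\fH_x$. Put $\wt H_x=1+\fH_x$,
$\wt J_x=1+\fJ_x$ and $\wt U_x=1+\fb_{x,0+}$. A second index $t$ or $t+$ means
intersection with the corresponding term of the filtration of $x$.

The set $\mathcal C(x,\beta,\psi)$ of \emph{semisimple characters} of
$\wt H_x$ is defined recursively. It is $\{1\}$ if $\beta=0$. Otherwise it
consists of the characters which are normalized by the stabilizer of $x$ in
$B^\times$, factor through $\det:B^\times\to E^\times$ on $\wt U_x$, and agree
on $\wt H_{x,(r_1/2)+}$ with $\psi_{\beta-\gamma_1}$ times an element of
$\mathcal C(x,\gamma_1,\psi)$. It is non-empty and independent of the
$\gamma_j$. All this, and the next proposition, holds for any character of
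conductor $\mi_F$ in place of $\psi$.

\begin{prop}\label{prop:GL}
Let $\wt\theta\in\mathcal C(x,\beta,\psi)$ and $0<t<r=r(\beta)$. All points and
numbers below are rational.

(i) There is a unique family $\wt\theta_y\in\mathcal C(y,\beta,\psi)$,
$y\in\wt\B(\beta)$, with $\wt\theta_x=\wt\theta$ and $\wt\theta_y=\wt\theta_z$
on $\wt H_y\cap\wt H_z$ for all $y,z$. It satisfies
${}^b\wt\theta_y=\wt\theta_{by}$ for $b\in B^\times$. The characters
$\wt\theta_z$ and ${}^g\wt\theta_y$ agree on their common domain if and only
if $g\in\wt J_zB^\times\wt J_y$.

(ii) The group $\wt J_x$ normalizes $\wt\theta$. For $X,Y\in\fJ_x$, the value
of $\wt\theta$ on the commutator of $1+X$ and $1+Y$ is
$\psi(\tr\beta[X,Y])$. The radical of this pairing on $\fJ_{x,t}$ is
$\fH_{x,t}$.

(iii) If $X\in\fa_{x,r-t}$ and $[\beta,X]\in\fa_{x,-t}$, then $g=1+X$
normalizes $\wt H_{x,t}$, and
$\wt\theta(ghg^{-1})=\wt\theta(h)\psi_{[\beta,X]}(h)$ for $h\in\wt H_{x,t}$.

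(iv) Let $\beta'\in\beta+\fa_{x,-t}$ be full, with $x\in\wt\B(\beta')$ and
$r(\beta')\geq t$. Then $\beta$ and $\beta'$ give the same group
$\wt H_{x,t}$, and the character $\wt\theta\psi_{\beta'-\beta}$ of this group
extends to an element of $\mathcal C(x,\beta',\psi)$.

(v) Let $\beta'$ be any full element. If
$\wt\theta'\in\mathcal C(x',\beta',\psi)$ intertwines with $\wt\theta$ in
$\wt G$, then $(x',\wt\theta')$ is $\wt G$-conjugate to $(y,\wt\theta_y)$ for
some $y\in\wt\B(\beta)$.
\end{prop}

Part (i) is the transfer of \cite[Proposition 3.26]{St05}, with the
intertwining formula of \cite[Theorem 3.22]{St05} and \cite[\S5]{Sk}. Parts
(ii)--(iv) are \cite[(3.4.1), (3.3.9), (3.3.18), (3.3.20)]{BK} for simple
strata, and are in \cite[\S3]{St05} in general. Part (v) combines the Matching
Theorem and the two Main Theorems of \cite{Sk}; see also
\cite[Theorems 10.1, 10.2]{SS}. Namely, matched blocks have the same
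dimension, ramification index and residue degree, so $y$ can be chosen
blockwise isomorphic to $x'$. Then $\wt\theta_y$ and $\wt\theta'$ have the same
endo-parameter, hence intertwine, hence are conjugate. We call a family as in
(i) \emph{compatible}.

An \emph{apartment} of $\wt\B(\beta)$ is the set of points split by a given
decomposition $V=\bigoplus V_m$ into $E$-lines. Any two points lie in an
apartment. Choose $0\neq v_m\in V_m$ and use the coordinates
$x_m=\max\{t\mid v_m\in x(t)\}$. The same $\gamma_j$ serve at all points of
the apartment, because they preserve the $V_m$. So the lattices \eqref{eq:HJ}
are the direct sums of their blocks in the spaces $\Hom_F(V_n,V_m)$, and these
blocks have the form
\begin{equation}\label{eq:blocks}
\begin{gathered}
\fb_{x,0+}^{mn}=\fb^{mn}(u+),\qquad u=x_n-x_m,\\
\fH_x^{mn}=\fb^{mn}(u+)+\mathfrak k^{mn}(u+),\qquad
\fJ_x^{mn}=\fb^{mn}(u+)+\mathfrak k^{mn}(u).
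\end{gathered}
\end{equation}
Here $\fb^{mn}$ and $\mathfrak k^{mn}$ are decreasing left continuous families
of $\ri_F$-modules, independent of $x$, with jumps in $\frac1M\Z$, where
$M=2\cdot N!$.

Two points lie in the same \emph{cell} if they give the same $\fa_{x,t}$ for
all $t\in\frac1M\Z$. In an apartment the cells are cut out by the hyperplanes
$x_n-x_m\in\frac1M\Z$. The groups $\wt U_x,\wt H_x,\wt J_x$ and the members of
a compatible family depend only on the cell of $x$. In this way they are
defined at irrational points too.

\begin{lem}\label{lem:int}
Let $x,y\in\wt\B(\beta)$. There is $\mathbf e\in\fa_{x,0}\cap\fa_{y,0}$ with
$s(\mathbf e)=1$. For $b\in B^\times$, we have
$\wt J_yb\wt J_x\cap B=\wt U_yb\wt U_x$.
\end{lem}

\begin{proof}
Take an element of $\fa_{x,0}\cap s^{-1}(1)$, and let $\mathbf e$ be its block
diagonal part for an apartment containing $x$ and $y$. For the second
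assertion, replace $x$ by $bx$ to reduce to $b=1$. If $j_yb'=j_x$ with
$b'\in B$, $j_y\in\wt J_y$ and $j_x\in\wt J_x$, then
$s(\mathbf ej_y)b'=s(\mathbf ej_x)$. Here $s(\mathbf ej_y)\in\wt U_y$ and
$s(\mathbf ej_x)\in\wt U_x$.
\end{proof}

\subsection{Unramified descent}

A \emph{stable algebra group} is a group $\wt K=1+\fm$, where $\fm\subset A$
is a stable compact $\ri_F$-module, closed under multiplication and
topologically nilpotent. We put $K=\wt K\cap G$. For a character $\xi$ of
$\wt K$, put $\wh\xi(g)=\xi(g\tau(g))$.

\begin{lem}\label{lem:descent}
Let $\wt K=1+\fm$ and $\wt K_i=1+\fm_i$, $i=1,2$, be stable algebra groups.

(i) The map $C(X)=(1+\lambda X)(1-\ov\lambda X)^{-1}$ is a bijection
$\fm^-\to K$. If $\fm_1$ has finite index in $\fm$, then
$[K:K_1]=[\fm:\fm_1]^{1/2}$. If in addition $\fm=\fm_1+\fm_2$, then
$K=K_1K_2$.

(ii) Every $u=\ov u\in\wt K$ has the form $\ov vv$ with $v\in\wt K$.

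(iii) A character $\xi$ of $\wt K$ is trivial on $K$ if and only if $\wh\xi=1$.

(iv) If $g\in\wt G$ and $\tau(g)\in\wt K_1g\wt K_2$, then $\wt K_1g\wt K_2$
meets $G$. If $g\in G$, then $\wt K_1g\wt K_2\cap G=K_1gK_2$.
\end{lem}

\begin{proof}
(i) The inverse of $C$ is $g\mapsto(g-1)(\lambda+\ov\lambda g)^{-1}$. Both
maps preserve congruences modulo the ideals $\varpi^k\fm$, so
$[K:K_1]=[\fm^-:\fm_1^-]=[\fm:\fm_1]^{1/2}$. In the last case this gives
$[K:K_1]=[K_2:K_1\cap K_2]$.

(ii) The equation $w+\lambda\ov\lambda w^2=u-1$ is solved by a power series in
$u-1$ over $\ri_0$ without constant term. Take $v=1+\lambda w$.

(iii) For $X\in\fm^-$ we have $\xi(C(X))=\wh\xi(1+\lambda X)$, which gives one
implication. Conversely, let $g\in\wt K$. By (ii),
$\ov\lambda g+\lambda\ov g=v\ov v$ with $v\in\wt K$. Define $X\in\fm$ by
$v^{-1}g\ov v^{-1}=1+\lambda X$. The preceding equation says that
$X+\ov X=0$. Hence $g\tau(g)=vC(X)v^{-1}$ and $\wh\xi(g)=\xi(C(X))$.

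(iv) If $\tau(g)=k_1gk_2$, then $\ov gk_1g\in\wt K_2$. So
$u_1=\lambda k_1+\ov{\lambda k_1}$ and $u_2=\ov gu_1g$ are hermitian elements
of $\wt K_1$ and $\wt K_2$. Write $u_i=\ov v_iv_i$; then $v_1gv_2^{-1}\in G$.
For the second assertion we may take $g=1$. If $k_1k_2\in G$, then
$\ov k_1k_1=(k_2\ov k_2)^{-1}$ equals $\ov vv$ for some
$v\in\wt K_1\cap\wt K_2$. Then $k_1v^{-1}\in K_1$ and $vk_2\in K_2$.
\end{proof}

\section{Semisimple characters for unramified unitary groups}\label{sec:char}

\subsection{Data and Heisenberg representations}

\begin{defn}
A \emph{datum} is a pair $(\beta,\wt\theta)$ of a full element $\beta\in\g$
and a compatible family $\wt\theta_x\in\mathcal C(x,\beta,\psi)$.
\end{defn}

Fix a datum and put $G'=G_\beta=G\cap B$. The involution permutes the fields
$E_i$. A pair of exchanged fields gives a factor $GL_{E_i}(V^i)$ of $G'$. A
stable field $E_i$ is generated by $F$ over its subfield of fixed elements, so
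it is unramified over that subfield. It gives an unramified unitary factor.

Let $\B'=\B(\beta)$ be the set of self-dual points of $\wt\B(\beta)$. On
$\ri_E$-lattices, duality for $f$ is duality for a suitable $E$-hermitian
form. So by unramified descent \cite[2.6.1]{Ti}, $\B'$ is the enlarged
building of $G'$. Its apartments come from Witt decompositions over $E$. Thus
each is the self-dual part of an apartment of $\wt\B(\beta)$ whose lines carry
an involution $m\mapsto m^*$, with $V_m\perp V_n$ for $n\neq m^*$. It is
defined there by setting each $x_m+x_{m^*}$ equal to a rational constant.

The cells of $\wt\B(\beta)$ cut $\B'$ into bounded rational polytopes, again
called cells, which form finitely many $G'$-orbits. Write $y\leq z$ if $y$
lies in the closure of the cell of $z$. For $x\in\B'$, the group
$P_x=G'\cap\fa_{x,0}$ is the parahoric subgroup fixing $x$, and
$U_x=G\cap\wt U_x$ is its pro-unipotent radical.

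By transport of structure, $\ov{\fH_x}=\fH_{\tau x}$ and
$\ov{\fJ_x}=\fJ_{\tau x}$. So for $x\in\B'$ the groups $\wt H_x$ and $\wt J_x$
are stable algebra groups. Put
\[
H_x=\wt H_x\cap G,\qquad J_x=\wt J_x\cap G,\qquad
\theta_x=\wt\theta_x|_{H_x}.
\]

\begin{lem}\label{lem:heis}
For $x\in\B'$ rational and $0<t<r(\beta)$ rational, the commutator pairing
given by $\theta_x$ on the abelian group $J_{x,t}/H_{x,t}$ is nondegenerate.
\end{lem}

\begin{proof}
Since $\fJ_x^2\subset\fH_x$, the map $C$ identifies this group with
$\fJ_{x,t}^-/\fH_{x,t}^-$. For $X,Y\in\g$ we have $\tr\beta[X,Y]\in F_0$, so
the pairing is $\psi_0(\tr\beta[X,Y])$. If $X$ is in its radical, then
$\tr\beta[X,\fJ_{x,t}^-]\subset\mi_0$. Hence
$\tr\beta[X,\fJ_{x,t}]\subset\mi_F$, and $X\in\fH_{x,t}$ by
Proposition~\ref{prop:GL}(ii).
\end{proof}

Extend $\theta_x$ to a maximal isotropic subgroup of $J_{x,t}$ and induce. We
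get the \emph{Heisenberg representation} of $J_{x,t}$. Its character is a
multiple of $\theta_x$ on $H_{x,t}$ and vanishes elsewhere. The
$\theta_x$-part of the group algebra over $R$ is its full matrix algebra. So
every $\theta_x$-isotypic representation of $J_{x,t}$ is its tensor product
with an $R$-module. For small $t$ we have $J_{x,t}=J_x$. We write
$(\eta_x,W_x)$ for the Heisenberg representation of $J_x$, chosen once for
each cell, and $d_x=[J_x:H_x]^{1/2}$ for its rank.

We say that $y$ lies \emph{between} $x$ and $z$ if the three points lie in an
apartment in which each $y_n-y_m$ lies weakly between $x_n-x_m$ and $z_n-z_m$.
This holds for the points of the segment from $x$ to $z$.

\begin{lem}\label{lem:index}
Let $x,y,z\in\B'$.

(i) $[J_x\cap J_y:H_x\cap H_y]=d_xd_y$.

(ii) If $y\leq z$, then $H_y\subset H_z$,
$\fJ_z=\fb_{z,0+}+(\fJ_y\cap\fJ_z)$, $J_z=U_z(J_y\cap J_z)$ and
$d_y=d_z[J_y:J_y\cap J_z]$.

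(iii) If $y$ lies between $x$ and $z$, then $U_y=(U_y\cap U_z)(U_y\cap U_x)$
and $[J_x:J_x\cap J_z]=[J_x:J_x\cap J_y][J_y:J_y\cap J_z]$.
\end{lem}

\begin{proof}
We compute with \eqref{eq:blocks} and pass to groups by
Lemma~\ref{lem:descent}(i). Put $q_{mn}(x)=[\fJ_x^{mn}:\fH_x^{mn}]$, so that
$d_x^4=\prod_{m,n}q_{mn}(x)$. The pairing of Proposition~\ref{prop:GL}(ii)
puts the blocks $(m,n)$ and $(n,m)$ in duality, so $q_{mn}(x)=q_{nm}(x)$.

(i) The block $(m,n)$ contributes $q_{mn}(x)$ to
$[\fJ_x\cap\fJ_y:\fH_x\cap\fH_y]$ if $x_n-x_m\geq y_n-y_m$, and $q_{mn}(y)$ if
$x_n-x_m\leq y_n-y_m$. Pairing it with $(n,m)$, we find that this index is
$d_x^2d_y^2$.

(ii) We may take $z$ very close to $y$. The blocks with $z_n-z_m=y_n-y_m$ are
the same at $y$ and $z$. If $z_n-z_m>y_n-y_m$, then
\[
\fJ_z^{mn}=\fH_z^{mn}=\fH_y^{mn},\qquad
\fJ_z^{nm}=\fH_z^{nm}=\fb_{z,0+}^{nm}+\fJ_y^{nm}.
\]
This gives the assertions on lattices, and
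$[\fJ_y:\fJ_y\cap\fJ_z]=d_y^2/d_z^2$.

(iii) In each block, the lattice at $y$ contains one of the lattices at $x$
and $z$ and is contained in the other.
\end{proof}

\subsection{Intertwining and conjugacy}

For $x\in\wt\B(\beta)$, define a character of $\wt H_x$ by
\[
\wh\theta_x(g)=\wt\theta_x(g)\,\wt\theta_{\tau x}(\tau g).
\]
Put $\psi'(z)=\psi(\ov z)$. By transport of structure, the second factor lies
in $\mathcal C(x,-\ov\beta,\psi')=\mathcal C(x,\beta,\psi')$. The character
$\psi\psi'=\psi_0\circ\tr_{F/F_0}$ has conductor $\mi_F$, and the recursive
definition shows that $\wh\theta_x\in\mathcal C(x,\beta,\psi\psi')$. The
family $\wh\theta$ is compatible, and $\wh\theta_{\tau x}\circ\tau=\wh\theta_x$.

Let $(\beta',\wt\theta')$ be a second datum, and let $x\in\B(\beta)$,
$x'\in\B(\beta')$ and $g\in G$. Apply Lemma~\ref{lem:descent}(iii) to the
quotient of $\wt\theta'_{x'}$ by ${}^g\wt\theta_x$ on their common domain. We
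obtain
\begin{equation}\label{eq:hat}
\theta'_{x'}\text{ and }{}^g\theta_x\text{ agree}
\iff\wh\theta'_{x'}\text{ and }{}^g\wh\theta_x\text{ agree},
\end{equation}
where agreement is meant on the common domain.

\begin{prop}\label{prop:intertwine}
Let $x,y\in\B'$ and $g\in G$. Then $\theta_y$ and ${}^g\theta_x$ agree if and
only if $g\in J_yG'J_x$. For $g\in G'$, we have $J_ygJ_x\cap G'=U_ygU_x$.
\end{prop}

\begin{proof}
The ``if'' part follows from Proposition~\ref{prop:GL}(i). Suppose that the
characters agree. By \eqref{eq:hat}, $g\in\wt J_yb\wt J_x$ for some
$b\in B^\times$. This double coset is $\tau$-stable, so
$\tau(b)\in\wt U_yb\wt U_x$ by Lemma~\ref{lem:int}. By
Lemma~\ref{lem:descent}(iv) we may take $b\in G'$, and then $g\in J_ybJ_x$.
The last assertion follows from the same two lemmas.
\end{proof}

\begin{prop}\label{prop:conj}
Let $(\beta,\wt\theta)$ and $(\beta',\wt\theta')$ be data. Suppose that
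$\theta_x$ and $\theta'_{x'}$ intertwine in $G$ for some $x\in\B(\beta)$ and
$x'\in\B(\beta')$. Then every member of either of the families $\theta$,
$\theta'$ is $G$-conjugate to a member of the other.
\end{prop}

\begin{proof}
Any two members of one family intertwine, so it is enough to show that
$\theta'_{x'}$ is conjugate to some $\theta_y$. We may assume that $x,x'$ are
rational and that $\theta_x$ and $\theta'_{x'}$ agree. Then $\wh\theta_x$ and
$\wh\theta'_{x'}$ agree, and Proposition~\ref{prop:GL}(v) gives
\[
(x',\wh\theta'_{x'})=j\cdot(y,\wh\theta_y),\qquad j\in\wt G,\ y\in\wt\B(\beta).
\]
By Proposition~\ref{prop:GL}(i), $j\in\wt J_xB^\times\wt J_y$. After changing
$y$, we may assume that $j\in\wt J_x$.

The left side is fixed by $\tau$. So $h=\ov jj\in\wt J_x$ carries
$(y,\wh\theta_y)$ to $(\tau y,\wh\theta_{\tau y})$. Thus
$h\in\wt J_{\tau y}b\wt J_y$ with $b\in B^\times$. Necessarily $by=\tau y$, so
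$h\in b\wt J_y$ and $h\fJ_y=\fJ_{\tau y}h$. In particular the coset
$h\wt J_y=h+h\fJ_y$ is stable. Since $b\in\wt J_x\wt J_y$,
Lemma~\ref{lem:int} allows us to take $b\in\wt U_x$. The hermitian element
$\lambda b+\ov{\lambda b}$ then lies in $h\wt J_y\cap\wt U_x$. Write it as
$\ov vv$ with $v\in\wt U_x$, and replace $(j,y)$ by $(jv^{-1},vy)$.

Now $h=\ov jj$ lies in $\wt J_y$, so $\tau y=hy=y$. By
Lemma~\ref{lem:descent}(ii), $h=\ov ww$ with $w\in\wt J_y$. The element
$jw^{-1}$ lies in $G$ and carries $\wh\theta_y$ to $\wh\theta'_{x'}$. We
conclude by \eqref{eq:hat}.
\end{proof}

Two data as in Proposition~\ref{prop:conj} are called \emph{equivalent}. The
proposition shows that this is an equivalence relation.

\section{Existence of semisimple characters}\label{sec:exist}

\subsection{Skew representatives}

The successive approximation in the next proof is adapted from
\cite[\S1]{St01}.

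\begin{lem}\label{lem:skew}
Let $x$ be self-dual and $\delta\in\g$. If $[x,t,\delta]$ is equivalent to a
semisimple stratum $[x,t,\gamma]$, then $\gamma$ can be chosen in $\g$.
\end{lem}

\begin{proof}
We omit $x$ from the notation. Let $\gamma'=\gamma+c$ with $c\in\fa_k$,
$k\geq-t$. Write $B,B'$ for the centralizers of $\gamma,\gamma'$, and
$E=F[\gamma]$. If $b'\in B'\cap\fa_j$, then
$[\gamma,b']=-[c,b']\in\fa_{j-t}$. As $r(\gamma)>t$,
Proposition~\ref{prop:strata}(i) gives $b'\in\fb_j+\fa_{j+}$. Thus
\begin{equation}\label{eq:grB}
\gr B'\subset\gr B.
\end{equation}
Suppose that $[x,t,\gamma']$ is also semisimple. Then equality holds by
symmetry. The centre of $\gr B$ is $\gr E$, so the primitive idempotents of
$E$ and $F[\gamma']$ are congruent modulo $\fa_{0+}$. For $b\in\fb_j$, choose
$z\in\fa_{j+}$ with $b+z\in B'$. Applying $s$ to $[\gamma+c,b+z]=0$ gives
$[s(c),b]\in\fb_{(j+k)+}$. Hence
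\begin{equation}\label{eq:central}
s(c)\in E+\fb_{k+}.
\end{equation}

We apply this to $\gamma'=-\ov\gamma$. Let $1_i$ be the primitive idempotents
of $E$. There is an involution $i\mapsto i^*$ with
$\ov{1_{i^*}}\equiv1_i$ modulo $\fa_{0+}$. The element
$u=\sum_i\ov{1_{i^*}}\,1_i$ is hermitian, satisfies
$u1_i=\ov{1_{i^*}}u$, and lies in the stable algebra group
$1+\{a\in\fa_{0+}\mid[\delta,a]\in\fa_{-t}\}$. Write $u=\ov vv$ in this group
and replace $\gamma$ by $v\gamma v^{-1}$. Then $\ov{1_i}=1_{i^*}$.

Replacing the blocks of a semisimple stratum by equivalent simple strata keeps
it semisimple. For each pair $i\neq i^*$, we replace $\gamma_{i^*}$ by
$-\ov{\gamma_i}$. This reduces us to the case where $E$ is a field and
$\gamma\neq0$.

Suppose that $c=-\gamma-\ov\gamma\in\fa_k$, with $k\geq-t$. By
\eqref{eq:central}, the last part of Proposition~\ref{prop:strata}(iii)
applies to $\gamma$ and $\lambda c$; if $k\geq0$, first multiply both by a
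large negative power of $\varpi$. It gives a simple stratum $[x,t,\gamma^{(1)}]$
with $\gamma^{(1)}\equiv\gamma+\lambda c=\pr(\gamma)$ modulo $\fa_{k+}$. So
$\gamma^{(1)}$ is skew modulo $\fa_{k+}$. Iterating, we get equivalent simple
strata $[x,t,\gamma^{(n)}]$ such that $\gamma^{(n)}$ tends to some
$\gamma^{(\infty)}\in\g$.

The fields $F[\gamma^{(n)}]$ all have degree $[E:F]$, since their graded rings
coincide. A subsequence converges in the Grassmannian of $A$ to a commutative
algebra of that dimension containing $\gamma^{(\infty)}$. The elements of $\wt G$
which carry $x$ to a translate of $x$ form, together with $0$, a closed subset
of $A$. So this algebra is a field and $x\in\wt\B(\gamma^{(\infty)})$. The
centralizer $B'$ of $\gamma^{(\infty)}$ has dimension at least $\dim B$, so
\eqref{eq:grB} is an equality. Hence \eqref{eq:simple} holds for
$\gamma^{(\infty)}$ because it holds for $\gamma$.
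\end{proof}

\subsection{Lowering the level}

\begin{thm}\label{thm:exhaust}
Every non-zero representation $\pi$ of $G$ contains $\theta_x$ for some datum
$(\beta,\wt\theta)$ and some $x\in\B(\beta)$.
\end{thm}

\begin{proof}
Given a datum, consider the set of $(x,t)\in\B(\beta)\times[0,\infty)$ such
that $\pi$ contains $\theta_x|_{H_{x,t+}}$. It is non-empty and $G'$-stable.
It is closed, because $H_{x,t+}\subset H_{y,u+}$ for $(y,u)$ near $(x,t)$, by
Lemma~\ref{lem:index}(ii). Over an apartment it is a union of polytopes cut
out by the hyperplanes $x_n-x_m\in\frac1M\Z$ and $t+x_n-x_m\in\frac1M\Z$. So
$t$ has a minimum $t(\beta,\wt\theta)$ on this set, attained at a rational
pair $(x,t)$.

The datum with $\beta=0$ satisfies $t(\beta,\wt\theta)<r(\beta)$. Suppose that
$0<t=t(\beta,\wt\theta)<r=r(\beta)$. We show that $t\in\frac1{N!}\Z$, and
that there is a datum with $t(\beta',\wt\theta')<t\leq r(\beta')$. The theorem
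then follows by descending induction.

\emph{Step 1: a nearby point.} The group $H_{x,t}/H_{x,t+}$ embeds in
$\g_{x,t}/\g_{x,t+}$, whose dual under $\psi_0\circ\tr$ is
$\g_{x,-t}/\g_{x,(-t)+}$. So $\pi$ contains a character $\theta_x\psi_c$ of
$H_{x,t}$ with $c\in\g_{x,-t}$. Let $b$ be the class of $s(c)$ in degree $-t$.
The uniqueness of $s$, applied to $a\mapsto\ov{s(\ov a)}$, gives
$\ov{s(c)}\in\ri_E^\times s(c)$. So $\mathcal D=(\gr E)[b]$ is closed under
adjoints for the nondegenerate hermitian form on $\gr_xV$.

Let $\mathcal F^1$ be a maximal totally isotropic graded
$\mathcal D$-submodule of $\gr_xV$. Choose a composition series
$\mathcal F^1\supset\mathcal F^2\supset\cdots$, and put
$\mathcal F^{1-j}=(\mathcal F^j)^\perp$. Every simple submodule of
$\mathcal F^0/\mathcal F^1$ is nondegenerate, hence a direct summand. So all
the quotients $\mathcal F^j/\mathcal F^{j+1}$ are semisimple.

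Take a small rational $\varepsilon>0$ and define a lattice function $y$ as
follows. A vector of $x(u)\setminus x(u+)$ whose class lies in
$\mathcal F^j\setminus\mathcal F^{j+1}$ belongs to $y(u')$ exactly when
$u'\leq u+j\varepsilon$. Then $y$ is a rational point of $\B(\beta)$ close to
$x$, and $\gr_yV=\bigoplus_j\mathcal F^j/\mathcal F^{j+1}$. We have
$s(c)\in\fb_{y,-t}$, and $\gr_yV$ is semisimple over the algebra generated by
$\gr E$ and the class of $s(c)$.

\emph{Step 2: a better $c$.} Take $\mathbf e$ as in Lemma~\ref{lem:int} and
put $c'=\pr(\mathbf e\,s(c))$, an element of $\g_{x,-t}\cap\g_{y,-t}$. By
Proposition~\ref{prop:strata}(i), $\mathbf e\,s(c)-c\in[\beta,\fa_{x,r-t}]$.
As $\pr$ commutes with $[\beta,\cdot\,]$, we get $c'-c=[\beta,X]$ with
$X\in\g_{x,r-t}$. In particular $s(c')=s(c)$. We have
$[\beta,C(X)]\equiv[\beta,X]$ modulo $\fa_{x,(-t)+}$. So by
Proposition~\ref{prop:GL}(iii), the element $C(X)\in G$ conjugates
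$\theta_x\psi_c$ to $\theta_x\psi_{c'}$. Thus $\pi$ contains the character
$\theta_x\psi_{c'}$ of $H_{x,t}$.

\emph{Step 3: moving to $y$.} For small $\varepsilon$ we have $x\leq y$ and
$\fa_{y,t}\subset\fa_{x,t}$. Lemma~\ref{lem:index}(ii) gives
$\fH_{y,t}\subset(\fb_{y,0+}+\fJ_x)\cap\fa_{x,t}=\fJ_{x,t}$. Also $\psi_{c'}$
is a character of $J_{x,t}$. The character of the Heisenberg representation of
$J_{x,t}$ is supported on $H_{x,t}$, and $\theta_x$ agrees with $\theta_y$. So
this representation contains $\theta_y|_{H_{y,t}}$. Applying this to
$\pi|_{J_{x,t}}\otimes\psi_{c'}^{-1}$, we see that $\pi$ contains the
character $\theta_y\psi_{c'}$ of $H_{y,t}$.

\emph{Step 4: refinement.} If $s(c)\in\fb_{y,(-t)+}$, then
$c'\in\g_{y,(-t)+}$. Then $\pi$ contains the restriction of $\theta_y$ to
$H_{y,t}$, which equals $H_{y,u+}$ for some $u<t$. This contradicts the
minimality of $t$. So the class of $s(c)$ acts invertibly on some simple
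submodule of $\gr_yV$, of dimension $n\leq N$ over $\gr F$. Its determinant
there has degree $-nt$, whence $t\in\frac1{N!}\Z$.

Apply Proposition~\ref{prop:strata}(iii) at $y$, and then Lemma~\ref{lem:skew}
at a level slightly below $t$. We get a full element $\beta'\in\g$ with
$y\in\B(\beta')$, $r(\beta')\geq t$ and $\beta'\equiv\beta+c'$ modulo
$\fa_{y,(-t)+}$. By Proposition~\ref{prop:GL}(iv), the character
$\wt\theta_y\psi_{c'}$ of $\wt H_{y,t}$ extends to a member of a compatible
family $\wt\theta'$ for $\beta'$. Then $t(\beta',\wt\theta')<t$, as required.
\end{proof}

\section{Hecke algebra isomorphisms}\label{sec:hecke}

In this section, we fix a datum $(\beta,\wt\theta)$. All objects indexed by
points of $\B'$ depend only on their cells.

Put $\Pi_x=\ind_{J_x}^G\eta_x$ (compact induction) and
$\He_{yx}=\Hom_G(\Pi_x,\Pi_y)$. We view $\He_{yx}$ as the module of compactly
supported functions $\phi:G\to\Hom_R(W_x,W_y)$ with
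$\phi(jgj')=\eta_y(j)\phi(g)\eta_x(j')$. Composition is given by
$(\phi'\phi)(g)=\sum_{h\in G/J_y}\phi'(h)\phi(h^{-1}g)$. Invariant hermitian
forms on the $W_x$ define adjoints $\phi^*(g)=\phi(g^{-1})^*$. We write
$\He(G//J_x,\eta_x)=\He_{xx}$.

Let $e_x$ be the Haar measure of $U_x$ of mass one and $\delta_g$ the point
mass at $g\in G'$. Let $\He'_{yx}$ be the $R$-module with basis
$e_y\delta_ge_x$, $g\in U_y\backslash G'/U_x$. It is
$\Hom_{G'}(\ind_{U_x}^{G'}1,\ind_{U_y}^{G'}1)$, and
$\He'_{xx}=\He(G'//U_x,1)$. Here $*$ is conjugate-linear, with
$(e_y\delta_ge_x)^*=e_x\delta_{g^{-1}}e_y$.

\begin{thm}\label{thm:hecke}
There are $R$-linear bijections $\Phi:\He'_{yx}\to\He_{yx}$, for $x,y\in\B'$,
which are compatible with composition and satisfy
$\supp\Phi(\phi)=J_y\supp(\phi)J_x$. For suitable positive definite forms on
the $W_x$, they commute with $*$. In particular there is a support-preserving
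$*$-isomorphism
\[
\He(G'//U_x,1)\simeq\He(G//J_x,\eta_x).
\]
\end{thm}

The proof occupies the rest of this section.

\subsection{Intertwining operators}

For $g\in G'$, let $L_{yx}(g)$ be the set of elements of $\He_{yx}$ supported
on $J_ygJ_x$, and put $L_{yx}=L_{yx}(1)$.

\begin{lem}\label{lem:lines}
Each $L_{yx}(g)$ is free of rank one, and $\He_{yx}$ is their direct sum over
$g\in U_y\backslash G'/U_x$.
\end{lem}

\begin{proof}
The direct sum is Proposition~\ref{prop:intertwine}. Since
${}^g\eta_x\simeq\eta_{gx}$, there is an isomorphism $\Pi_x\to\Pi_{gx}$
supported on $gJ_x$. Composing with it reduces us to $g=1$. The module
$L_{yx}=\Hom_{J_x\cap J_y}(W_x,W_y)$ is a direct summand of a free module of
finite rank. By orthogonality of characters its rank is
$d_xd_y/[J_x\cap J_y:H_x\cap H_y]$, which is $1$ by Lemma~\ref{lem:index}(i).
\end{proof}

\begin{lem}\label{lem:local}
Let $y\leq z$ and let $T$ generate $L_{zy}$.

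(i) The map $w\mapsto(j\mapsto T(1)\eta_y(j)w)$ is an isomorphism of $\eta_y$
onto $\ind_{J_y\cap J_z}^{J_y}\eta_z$.

(ii) There is an action $u\mapsto\omega(u)\in L_{yy}(u)$ of $U_z/U_y$ on
$\Pi_y$ such that $T\omega(u)=T$ and $T$ maps the invariants isomorphically
onto $\Pi_z$.

(iii) $TL_{yx}=L_{zx}$ for all $x\in\B'$.
\end{lem}

\begin{proof}
The group $U_z\subset P_y$ normalizes $J_y$. By Lemma~\ref{lem:index}(ii),
$K=U_zJ_y$ equals $J_zJ_y$. Put $\eta=\ind_{J_z}^K\eta_z$. By the same lemma,
$\eta|_{J_y}=\ind_{J_y\cap J_z}^{J_y}\eta_z$ is $\theta_y$-isotypic of rank
$d_y$. So we may view $\eta$ as an extension of $\eta_y$ to $K$. Put
$(\omega(u)\varphi)(g)=\eta(u)\varphi(u^{-1}g)$ for $\varphi\in\Pi_y$. The
invariants form $\ind_K^G\eta=\Pi_z$. Averaging over the $p$-group $U_z/U_y$
is a split surjection $\Pi_y\to\Pi_z$ supported on $K$, hence a generator of
$L_{zy}$. This proves (i) and (ii).

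For $g\in G'$, the elements of $TL_{yx}(g)$ are supported on $KgJ_x$, and
$KgJ_x\cap G'=U_zgU_x$. So $TL_{yx}(g)\subset L_{zx}(g)$. Since $T$ is split
surjective, $T\He_{yx}=\He_{zx}$. Therefore
\[
L_{zx}=\sum_{u\in U_z}TL_{yx}(u)=\sum_{u\in U_z}T\omega(u)L_{yx}=TL_{yx}.
\qedhere
\]
\end{proof}

The order complex of the set of cells triangulates $\B'$, which is
contractible. We use this in the following form:

\smallskip
\noindent$(\dagger)$ \emph{Given non-empty sets $S_y$ indexed by the cells, and
transitive bijections $S_y\to S_z$ for $y\leq z$, each element of any one
$S_y$ extends uniquely to a family respected by all the bijections.}
\smallskip

Fix a cell $o$ and choose a generator $\phi_y$ of $L_{yo}$ for each $y$. For
$y\leq z$, Lemma~\ref{lem:local}(iii) gives a unique generator $T_{zy}$ of
$L_{zy}$ with $T_{zy}\phi_y=\phi_z$. These generators are transitive. For each
$x$, apply $(\dagger)$ to the sets of generators of the $L_{yx}$. We obtain
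unique generators $T_{yx}$ of $L_{yx}$, for all $x$ and $y$, such that
\begin{equation}\label{eq:T}
T_{xx}=1,\qquad T_{zy}T_{yx}=T_{zx}\quad\text{whenever }y\leq z.
\end{equation}

A \emph{lift} of $g\in G'$ is a pair $\wh g=(g,(\wh g_x)_x)$, where
$\wh g_x:\Pi_x\to\Pi_{gx}$ generates $L_{gx,x}(g)$ and
\begin{equation}\label{eq:lift}
\wh g_yT_{yx}=T_{gy,gx}\,\wh g_x\qquad\text{for all }x,y.
\end{equation}
By $(\dagger)$, there is a family satisfying \eqref{eq:lift} for $x\leq y$,
unique up to $R^\times$. It satisfies \eqref{eq:lift} for all $x,y$, because
the operators $\wh g_y^{-1}T_{gy,gx}\wh g_x$ have the characterizing property
\eqref{eq:T}. So the lifts form a central extension
\[
1\to R^\times\to\wh G'\to G'\to1.
\]
We omit the index of $\wh g_x$ when the source is clear.

Put $\mathcal U=\bigcup_xU_x$. For $u\in U_x$, let $\iota(u)$ be the lift with
$\iota(u)_x=1$. If also $u\in U_y$, then $\iota(u)_y$ is a scalar, which is $1$
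by \eqref{eq:lift}. So $\iota$ is well defined on $\mathcal U$. It is a
homomorphism on each $U_x$, and $\wh g\iota(u)\wh g^{-1}=\iota(gug^{-1})$. In
the situation of Lemma~\ref{lem:local}(ii), \eqref{eq:lift} gives
$\iota(u)_y=\omega(u)$.

\begin{lem}\label{lem:product}
For all $x,y,z\in\B'$,
\[
T_{zy}T_{yx}=\int_{U_y}T_{z,ux}\,\iota(u)_x\,de_y(u).
\]
If $y$ lies between $x$ and $z$, then $T_{zy}T_{yx}=T_{zx}$.
\end{lem}

\begin{proof}
By \eqref{eq:lift}, the integrand is left invariant under $U_y\cap U_z$ and
right invariant under $U_y\cap U_x$. So the integral is a finite average, and
the second assertion follows from the first by Lemma~\ref{lem:index}(iii).

Fix $x,y$, and let $D_z\in\He_{zx}$ be the difference of the two sides. Then
$D_y=0$, and $D_{z'}=T_{z'z}D_z$ for $z\leq z'$. By \eqref{eq:lift}, we also
have $\iota(v)D_z=D_z$ for $v\in U_y\cap P_z$. A segment starting at $y$
passes through finitely many cells, and consecutive cells are comparable. Let
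$z'$ and $z$ be points of consecutive cells on it, in this order, and suppose
that $D_{z'}=0$. If $z'\leq z$, then $D_z=0$. If $z\leq z'$, then
$U_{z'}=U_z(U_{z'}\cap U_y)$ by Lemma~\ref{lem:index}(iii). So $D_z$ takes its
values in the $U_{z'}$-invariants of $\Pi_z$, on which $T_{z'z}$ is injective.
Again $D_z=0$.
\end{proof}

\subsection{Splitting the central extension}

The next lemma is not needed when $p=2$. Its characters play the role of the
quadratic twist of Fintzen, Kaletha and Spice \cite{FKS}.

\begin{lem}\label{lem:sign}
Let $p$ be odd. There is a $G'$-equivariant family of characters
$\epsilon_x:P_x\to\{\pm1\}$ such that, for $y\leq z$ and $k\in P_z$, the sign
of the permutation $k$ of $J_y/(J_y\cap J_z)$ is $\epsilon_y(k)\epsilon_z(k)$.
\end{lem}

\begin{proof}
For commensurable $k$-stable lattices, let $(\mathcal L:\mathcal L')$ be the
product of the signs of $k$ on $\mathcal L/(\mathcal L\cap\mathcal L')$ and
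$\mathcal L'/(\mathcal L\cap\mathcal L')$. The sign of an automorphism is
multiplicative in exact sequences of abelian groups of odd order. So
$(\mathcal L:\mathcal L')(\mathcal L':\mathcal L'')=(\mathcal L:\mathcal L'')$.

On a finite group $GL_n$ or $U_n$, let $\zeta_n$ be the determinant followed
by the quadratic character of $GL_1$ or $U_1$. The unitary group of
$\fa_{x,0}/\fa_{x,0+}$ is a product of such groups. Let $\chi_x$ be the
product of the characters $\zeta_n^{n-1}$ of its factors. Define $\chi'_x$ in
the same way from $\fb_{x,0}/\fb_{x,0+}$. We claim that, on $P_z$,
\[
\chi_y\chi_z=(\g_{z,0+}:\g_{y,0+}),\qquad
\chi'_y\chi'_z=(\fb_{z,0+}^-:\fb_{y,0+}^-).
\]
The right sides are the signs on the nilradicals of parabolic subalgebras. By
transitivity, it suffices to treat a maximal parabolic subgroup of one factor.
Recall that the sign of a linear map is the quadratic character of its
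determinant. For the Levi subgroup $GL_a\times GL_b$ of $GL_{a+b}$, both sides
are $\zeta_a^b\zeta_b^a$. For the Levi subgroup $GL_a\times U_b$ of
$U_{2a+b}$, the character $\zeta_{2a+b}$ restricts to $\zeta_a\zeta_b$, so the
left side is $\zeta_a^{a+b}$. The nilradical is built from the $a\times b$
matrices and the skew-hermitian $a\times a$ matrices. Their signs are
$\zeta_a^b$ (elements of norm one are squares) and $\zeta_a^a$. This proves the
claim.

Put $\epsilon_x=(\g_{x,0+}:\fJ_x^-)\chi_x\chi'_x$. By
Lemma~\ref{lem:index}(ii),
$\fJ_z/(\fJ_y\cap\fJ_z)\simeq\fb_{z,0+}/\fb_{y,0+}$. Hence
$\epsilon_y\epsilon_z=(\fJ_y^-:\fJ_y^-\cap\fJ_z^-)$, and $C$ identifies this
quotient with $J_y/(J_y\cap J_z)$.
\end{proof}

\begin{prop}\label{prop:split}
The map $\iota$ extends to a homomorphic section $G'\to\wh G'$.
\end{prop}

\begin{proof}
\emph{Step 1: determinants.} Let $\wh P_x$ be the inverse image of $P_x$. For
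a lift $\wh k$ of $k\in P_x$, put $\kappa_x(\wh k)=\wh k_x(k)\in GL(W_x)$.
This is a representation of $\wh P_x$, and $\kappa_x(\wh k)$ conjugates
$\eta_x(j)$ to $\eta_x(kjk^{-1})$. For $u\in U_x$ we have
$\kappa_x(\iota(u))=\eta_x(u)$. The group $R^\times/\mu$ is uniquely
$p$-divisible. So we can define a homomorphism
\[
\Delta_x=\epsilon_x\cdot(\det\kappa_x)^{1/d_x}:\wh P_x\to R^\times/\mu,
\]
where $\epsilon_x=1$ if $p=2$. On $R^\times$ it is the quotient map. The
family $\Delta_x$ is equivariant under conjugation by $\wh G'$.

Let $y\leq z$ and $k\in P_z$. Evaluating \eqref{eq:lift} at $k$ gives
$\kappa_z(\wh k)T_{zy}(1)=T_{zy}(1)\kappa_y(\wh k)$. So in the model of
Lemma~\ref{lem:local}(i), $\kappa_y(\wh k)$ sends a function $\varphi$ to
$j\mapsto\kappa_z(\wh k)\varphi(k^{-1}jk)$. This is a block monomial matrix,
and $\det\eta_z$ has values in $\mu$. If $\sigma$ is the sign of $k$ on
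$J_y/(J_y\cap J_z)$, we get
\[
\det\kappa_y(\wh k)\equiv\sigma^{d_z}\det\kappa_z(\wh k)^{d_y/d_z}\pmod\mu.
\]
For $p=2$ we have $\sigma\in\mu$; for odd $p$ we use Lemma~\ref{lem:sign}. In
both cases $\Delta_y=\Delta_z$ on $\wh P_z$.

\emph{Step 2: parahoric subgroups.} The group $\ker\Delta_x$ is a central
extension of $P_x$ by $\mu$. Choose an open cell $z\geq x$. Then $U_z$ is a
Sylow pro-$p$ subgroup of $P_x$, and
$\iota(U_z)\subset\ker\Delta_z\subset\ker\Delta_x$. Every element of
$\mathcal U\cap P_x$ is $P_x$-conjugate into $U_z$, so
$\iota(\mathcal U\cap P_x)\subset\ker\Delta_x$.

Let $\mathcal V:\ker\Delta_x\to\mu$ be the group-theoretic transfer to the
subgroup $\mu\times\iota(U_z)$, followed by the projection to $\mu$. On $\mu$
it is the $[P_x:U_z]$-th power map, which is bijective. For
$u\in\mathcal U\cap P_x$, the transfer of $\iota(u)$ is a product of elements
$\wh k\iota(u)^n\wh k^{-1}=\iota(ku^nk^{-1})$ with $ku^nk^{-1}\in U_z$. So
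$\mathcal V(\iota(u))=1$. Thus $\ker\mathcal V$ is the image of a homomorphic
section $\iota_x:P_x\to\ker\Delta_x$ equal to $\iota$ on $\mathcal U\cap P_x$.
Such a section is unique, since a homomorphism $P_x\to\mu$ which is trivial on
$U_z$ is trivial.

By uniqueness, the $\iota_x$ are equivariant under $\wh G'$, and
$\iota_y=\iota_z$ on $P_z$ for $y\leq z$. An element fixing two points fixes
the segment between them, so $\iota_x=\iota_y$ on $P_x\cap P_y$ for all $x,y$.
The group $G^0$ generated by the $P_x$ acts on the reduced building of $G'$
with a closed alcove as strict fundamental domain. As the building is simply
connected, $G^0$ is the amalgam of the parahoric subgroups of the faces of
this alcove. So the $\iota_x$ extend to a homomorphic section $\iota$ on
$G^0$. Its image is normal in $\wh G'$, by equivariance.

\emph{Step 3: translations.} An unramified unitary group is generated by its
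parahoric subgroups. So $G'/G^0$ is free abelian, with one generator for each
general linear factor. Fix an apartment of $\B'$, with lines $V_m$. For each
pair $\{m,m^*\}$ with $m\neq m^*$, let $g_m\in G'$ act on $V_m$ by a
uniformizer of its field $E_i$, preserve $V_{m^*}$, and act trivially on the
other lines. The $g_m$ generate a free abelian group $D$, which maps onto
$G'/G^0$ and acts on the apartment by a full lattice of translations. We claim
that the inverse image of $D$ in $\wh G'$ is abelian. The proposition then
follows by choosing elements of $D$ which give a basis of $G'/G^0$, and
lifting them arbitrarily.

Choose an open convex cone of translations on which none of the linear forms
$x_n-x_m$ changes sign. The set $D^+$ of elements of $D$ in this cone
generates $D$. Take $x$ in an open cell of the apartment, and for a lift
$\wh g$ put $\phi_{\wh g}=T_{x,gx}\wh g_x$. This is a generator of $L_{xx}(g)$.
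Let $g,h\in D^+$. Then $gx$ lies between $x$ and $ghx$, so
Lemma~\ref{lem:product} gives $\phi_{\wh g}\phi_{\wh h}=\phi_{\wh g\wh h}$. By
Lemma~\ref{lem:index}(iii),
\[
[J_xghJ_x:J_x]=[J_xgJ_x:J_x][J_xhJ_x:J_x].
\]
So only the coset $gJ_x$ contributes to the value of the product at $gh$, and
\begin{equation}\label{eq:value}
\phi_{\wh g\wh h}(gh)=\phi_{\wh g}(g)\,\phi_{\wh h}(h).
\end{equation}

Let $\mathcal M$ be the Levi subgroup of $G$ which is the product of the groups
$GL_F(V_m)$, one for each pair, and of the unitary group of
$\bigoplus_{m=m^*}V_m$. The group $J_x\cap\mathcal M$ is the product of its
intersections with these factors. The element $g_m$ normalizes one factor and
centralizes the others. Since the cell of $x$ is open,
$\fJ_x^{mn}=\fH_x^{mn}$ for all blocks outside $\mathcal M$. So
$J_x=(J_x\cap\mathcal M)H_x$. Hence, over $\C$, the restriction of $\eta_x$ to
$J_x\cap\mathcal M$ is irreducible, and is a tensor product over the factors.

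For $g\in D^+$, the non-zero operator $\phi_{\wh g}(g)$ intertwines this
restriction with its $g$-conjugate. So each $g_m$ preserves its isomorphism
class, and is implemented by an operator $Q_m$ acting on one tensor factor.
The $Q_m$ commute. By Schur's lemma, $\phi_{\wh g}(g)$ and $\phi_{\wh h}(h)$
are scalar multiples of monomials in the $Q_m^{\pm1}$, so they commute. Now
\eqref{eq:value} gives $\phi_{\wh g\wh h}=\phi_{\wh h\wh g}$, that is,
$\wh g\wh h=\wh h\wh g$. This proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hecke}}

We first choose the hermitian forms. Start with the standard form on the
monomial representation $W_x$. For $y\leq z$, the adjoint $T_{zy}^*$ generates
$L_{yz}$, so $T_{zy}T_{zy}^*$ is a positive unit of $R$. These units are
multiplicative along chains of cells. By $(\dagger)$, we can rescale the forms
by positive units so that all of them are $1$. Since $T_{zy}T_{yz}=1$, we then
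have $T_{zy}^*=T_{yz}$ for comparable cells. By Lemma~\ref{lem:product}, every
$T_{yx}$ is a product of such operators along a segment. Hence
$T_{yx}^*=T_{xy}$ for all $x,y$.

It follows from \eqref{eq:lift} that the positive unit $\wh g_x^*\wh g_x$ is
independent of $x$. It defines a character of $\wh G'$ which is trivial on
$\iota(\mathcal U)$. Dividing the section of Proposition~\ref{prop:split} by
the positive square root of this character, we may assume that every
$\iota(g)_x$ is unitary.

Now define
\[
\Phi(e_y\delta_ge_x)=T_{y,gx}\,\iota(g)_x.
\]
By \eqref{eq:lift}, the right side depends only on $U_ygU_x$. It generates
$L_{yx}(g)$, so $\Phi$ is bijective and preserves supports, by
Lemma~\ref{lem:lines}. By \eqref{eq:lift} and Lemma~\ref{lem:product},
\begin{align*}
\Phi(e_z\delta_he_y)\Phi(e_y\delta_ge_x)
&=T_{z,hy}T_{hy,hgx}\,\iota(hg)\\
&=\int_{U_y}T_{z,hugx}\,\iota(hug)\,de_y(u)
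=\Phi(e_z\delta_he_y\delta_ge_x).
\end{align*}
Finally,
$(T_{y,gx}\iota(g))^*=\iota(g)^{-1}T_{gx,y}=T_{x,g^{-1}y}\,\iota(g^{-1})$, so
$\Phi$ commutes with $*$. \qed

\section{Classification of smooth representations}\label{sec:class}

\subsection{Reduction to level zero}

Let $R'$ be a commutative $R$-algebra. The level zero category
$\Rep^0_{R'}(G_\beta)$ consists of the representations generated by their
$U_x$-fixed vectors, $x\in\B(\beta)$. With the section $\iota$ chosen above,
$kj\mapsto\kappa_x(\iota(k))\eta_x(j)$ is an extension of $\eta_x$ to
$P_xJ_x$. We denote it again by $\kappa_x$.

\begin{thm}\label{thm:main}
Let $G$ be an unramified unitary group over a non-archimedean local field of
any residual characteristic $p$, and let $R'$ be a commutative
$\ov{\Z}[1/p]$-algebra. Then
\[
\Rep_{R'}(G)=\prod_{[\beta,\wt\theta]}\Rep_{R'}(G)^{[\beta,\wt\theta]},
\]
where the product is over the equivalence classes of data, and a factor
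consists of the representations generated by their $\theta_x$-isotypic parts,
$x\in\B(\beta)$. For each datum there is an equivalence of categories
\[
\Rep^0_{R'}(G_\beta)\simeq\Rep_{R'}(G)^{[\beta,\wt\theta]}.
\]
For every representation $\rho$ of $P_x/U_x$, it sends
$\ind_{P_x}^{G_\beta}\rho$ to $\ind_{P_xJ_x}^G(\kappa_x\otimes\rho)$.
\end{thm}

\begin{proof}
Our functors are $R$-linear, so it suffices to take $R'=R$. For each class
$\Theta$ choose a datum. Let $\Pi_\Theta$ be the sum of the $\Pi_x$ over
representatives of the $G_\beta$-orbits of cells. It is finitely generated and
projective, since the $J_x$ are pro-$p$. Also $\ind_{H_x}^G\theta_x$ is a
multiple of $\Pi_x$. For $\Theta\neq\Theta'$ we have
$\Hom_G(\Pi_\Theta,\Pi_{\Theta'})=0$, because the characters do not intertwine.

For a representation $\pi$, let $\pi_\Theta$ be the sum of the images of all
maps $\Pi_\Theta\to\pi$. By Proposition~\ref{prop:conj}, it does not depend on
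the chosen datum. By projectivity, neither $\pi/\sum_\Theta\pi_\Theta$ nor
$\pi_\Theta\cap\sum_{\Theta'\neq\Theta}\pi_{\Theta'}$ receives a non-zero map
from any $\Pi_{\Theta''}$. Both vanish by Theorem~\ref{thm:exhaust}. This gives
the product decomposition, and $\Pi_\Theta$ is a progenerator of its factor.

The corresponding sum of the $\ind_{U_x}^{G_\beta}1$ is a progenerator of
$\Rep_R^0(G_\beta)$ \cite[Appendix]{Dat}. By Theorem~\ref{thm:hecke}, the two
progenerators have isomorphic endomorphism rings. So the categories are
equivalent, and $\ind_{U_x}^{G_\beta}1$ corresponds to $\Pi_x$, compatibly with
the actions of $P_x/U_x$. Tensoring with $\rho$ and taking coinvariants gives
the last assertion.
\end{proof}

Fix Haar measures on $G$ and $G_\beta$. By Lemma~\ref{lem:index}(ii), the
number
\[
c_\beta=d_x\,\mathrm{vol}(U_x)/\mathrm{vol}(J_x)
\]
is independent of $x\in\B(\beta)$.

\begin{cor}\label{cor:plancherel}
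Theorem~\ref{thm:main} gives a bijection from the disjoint union, over
$[\beta,\wt\theta]$, of the sets of irreducible complex level zero
representations of $G_\beta$ onto the set of irreducible complex
representations of $G$. A representation is tempered if and only if its image
is. Plancherel measure is multiplied by $c_\beta$. In particular, if $G_\beta$
has compact centre, then discrete series correspond and formal degrees are
multiplied by $c_\beta$.
\end{cor}

\begin{proof}
We use the transfer theorem of \cite{BHK}. It concerns an isomorphism between
Hecke algebras of irreducible representations $(K,\sigma)$ of open compact
subgroups, which preserves $*$ and the functional
$\phi\mapsto\tr\phi(1)/\dim\sigma$. Such an isomorphism identifies the parts
of the tempered duals containing these representations, and matches the
Plancherel measures multiplied by $\mathrm{vol}(K)/\dim\sigma$. Our
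isomorphisms preserve the functional because they are unital and preserve
supports. Apply this at each $x$.
\end{proof}

\subsection{Ramified unitary groups}

We finish by showing that, for $p=2$, the hypothesis on $F/F_0$ cannot be
removed.

\begin{prop}\label{prop:ramified}
Let $F/F_0$ be a ramified quadratic extension of finite extensions of
$\mathbf Q_2$, and let $G=U(n,n)$, $n\geq1$. There is a complex Bernstein block
of $G$ which has no equivalence, matching tempered irreducible
representations, with a level zero block of the centralizer $G_\beta$ of any
semisimple $\beta\in\mathrm{Lie}(G)$.
\end{prop}

\begin{proof}
We use two known facts. First, the principal series of $U(1,1)$ attached to a
character $\xi$ of $F^\times$ is reducible exactly when $\xi|_{F_0^\times}$ is
$|\cdot|^{\pm1}$ or the quadratic character $\omega_{F/F_0}$. In the last case
it is the sum of two non-isomorphic representations with the same Jacquet
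module \cite[\S11.1]{Rog}. Second, parabolic induction from a Levi subgroup
containing the stabilizer of an inertial class is an equivalence of the
corresponding blocks \cite{Roche}.

Let $T=(F^\times)^n$ be the diagonal torus and $T^0=(\ri_F^\times)^n$. Choose
a unitary character $\xi=\xi_1\otimes\dots\otimes\xi_n$ with
$\xi_1|_{F_0^\times}=\omega_{F/F_0}$, such that the stabilizer of $\xi|_{T^0}$
in the Weyl group is generated by the sign change in the first coordinate. The
block of $\xi$ is then induced from $U(1,1)\times(F^\times)^{n-1}$. As
$\omega_{F/F_0}$ is ramified, no unramified twist of $\xi_1$ restricts to
$|\cdot|^{\pm1}$. So irreducible representations in this block with the same
supercuspidal support have the same exponents. By Casselman's criterion, the
block has the following properties:
\begin{enumerate}
\item[(a)] two distinct irreducible representations share a supercuspidal
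support;
\item[(b)] a tempered irreducible representation never shares its support with
a non-tempered one.
\end{enumerate}

An equivalence as in the statement preserves the centre of the block. So it
preserves (a), (b) and the dimension $n$ of the centre. Hence $G_\beta$ has
split rank $n$, and we may assume that $\beta\in\mathrm{Lie}(T)$. Then
$G_\beta$ is a product of groups $GL_m(F)$ and $U(m,m)$, and the block of
$G_\beta$ is that of a level zero character $\xi'$ of $T$.

By (a) and the second fact, a non-trivial element of the Weyl group of
$G_\beta$ fixes $\xi'|_{T^0}$. The characters $\xi'_i|_{\ri_F^\times}$ are
Galois invariant and have odd order. So either $\xi'_i=(\xi'_j)^{\pm1}$ on
$\ri_F^\times$ for a root $e_i\mp e_j$ of $G_\beta$, or $\xi'_i$ is unramified
for a root $2e_i$ of $G_\beta$. Consider the Levi subgroup of semisimple rank
one attached to this root. In both cases, an unramified twist of $\xi'$ is the
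support of a unitary character of this subgroup and of the corresponding twist
of its Steinberg representation. Inducing these two representations to
$G_\beta$ contradicts (b).
\end{proof}

\end{document}
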